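# A Siegel–Shidlovskii theorem for divergent series of Euler type

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Gompertz function $e^xE_1(x)$ is the Borel sum of Euler's divergent series. The Siegel–Shidlovskii theorem is conjectured to hold for all Borel sums of this kind (André's Э-functions). We prove the conjectured equality of transcendence degrees for every such system at almost all rational points. When the monodromy is finite, we prove it at all but finitely many algebraic points. In particular, the two numbers $\gamma+\log x$ and $e^xE_1(x)$ approximated by Van Assche and Wolfs are algebraically independent for almost all rational $x>0$. The irrationality of $\gamma$ and of $eE_1(1)$ is not settled here.

## 1. Introduction

Van Assche and Wolfs [VW] construct rational approximations to $\gamma+\log x$ and to
$$\delta(x)=e^xE_1(x)=\int_0^\infty\frac{e^{-xt}}{1+t}\,dt\ \sim\ \sum_{n\ge0}(-1)^n n!\,x^{-n-1}.$$
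The aim of such constructions is to decide the arithmetic nature of these numbers. By the Hermite–Lindemann theorem, $\gamma+\log x$ is algebraic for at most one algebraic $x>0$. The function $\delta$ is the simplest case of a general open problem, which we now describe.

Put $k=\overline{\mathbb Q}\subset\mathbb C$. A *G-function* is a series $g(t)=\sum a_nt^n\in k[[t]]$ that satisfies a linear differential equation over $k(t)$, such that the conjugates of $a_n$ and a common denominator of $a_0,\dots,a_n$ grow at most geometrically. The series $\sum a_nx^n/n!$ is then an *E-function*. If $g$ continues analytically along the ray $\arg t=\theta$, we call
$$f(x)=\int_0^{e^{i\theta}\infty}g(t)e^{-xt}\,dt\ \sim\ \sum_{n\ge0}n!\,a_n\,x^{-n-1}$$
a *Borel sum* in direction $\theta$. The series diverges unless $g$ is a polynomial. The function $f$ extends from the sector $|\arg x+\theta|<\pi/2$ to the Riemann surface of $\log x$ (see §2). We take values at $\xi\in k^\times$ with $-\pi<\arg\xi\le\pi$.

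Suppose a vector $Y$ of E-functions satisfies $Y'=AY$ with $A\in M_n(k(x))$. The Siegel–Shidlovskii theorem [Sh] says that
$$\operatorname{trdeg}_{\mathbb Q}\mathbb Q(Y(\xi))=\operatorname{trdeg}_{k(x)}k(x)(Y)\tag{1}$$
for every $\xi\in k^\times$ that is not a pole of $A$. The problem is to prove (1) for Borel sums.

### Previous results

* The approximations in [Ap], [HP] and [VW] have error $q_n^{-r(n)}$ with $r(n)\to0$. The irrationality criterion requires $\liminf r(n)>1$.
* For algebraic $\xi>0$, at least two of $e^\xi$, $\gamma+\log\xi$, $\delta(\xi)$ are algebraically independent (Rivoal [Ri], following Shidlovskii and Mahler [Ma]; see also [Ap]). So one of $\gamma$, $\delta(1)$ is transcendental. This statement allows $\delta(\xi)$ to be rational for every rational $\xi>0$.
* For general Borel sums, analogues of the Siegel–Shidlovskii and Beukers theorems have been obtained conditionally on a conjecture of Fischler and Rivoal [Fe], [FR2].
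* Unconditional general results exist for the $p$-adic sums of these series. They exclude relations that hold at all primes simultaneously [BCY].

I know of no earlier unconditional transcendence theorem for the complex values of general Borel sums. This account and the references are from memory.

### New results

Call $X\subset k^\times$ *sparse* if there is a constant $C$ such that every subgroup of $k^\times$ of finite rank $r$ contains at most $C(r+1)$ elements of $X$.

The fractions $\pm a/b$ with $1\le a,b\le N$ lie in a group of rank $\pi(N)$, the number of primes up to $N$. A sparse set therefore contains only $O(N/\log N)$ of these $\asymp N^2$ fractions. It also has density zero in the integers, and it meets each geometric progression in a finite set.

Let $\mathbb L=k(e^\alpha:\alpha\in k)$.

**Theorem 1.** *Let $Y$ be a vector of Borel sums in a common direction, with $Y'=AY$ and $A\in M_n(k(x))$. For $\xi\in k^\times$ put*
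$$m=\operatorname{trdeg}_{k(x)}k(x)(Y),\qquad \tau(\xi)=\operatorname{trdeg}_{\mathbb L}\mathbb L(Y(\xi)).$$

* *(a) $\tau(\xi)=m$ for all $\xi$ outside a sparse set.*
* *(b) $\tau(\xi)\ge m-1$ for all but finitely many $\xi$.*
* *(c) If $Y$ has finitely many branches, then $\tau(\xi)=m$ for all but finitely many $\xi$.*

*Whenever $\tau(\xi)=m$, equality (1) holds.*

**Corollary 2.** *Let $f=(f_1,\dots,f_n)$ be any Borel sums in a common direction. There is a sparse set $X$, finite if $f$ has finitely many branches, such that the following hold for $\xi\in k^\times\setminus X$.*

* *(i) $\operatorname{trdeg}_{\mathbb L}\mathbb L(f(\xi))=\operatorname{trdeg}_{k(x)}k(x)(f)$.*
* *(ii) Every $Q\in k[X_1,\dots,X_n]$ with $Q(f(\xi))=0$ is the specialization at $x=\xi$ of some $\widetilde Q\in k[x,X_1,\dots,X_n]$ with $\widetilde Q(x,f(x))=0$.*

*In particular, a Borel sum whose series diverges takes transcendental values at all $\xi\in k^\times$ outside a sparse set.*

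For example, $\int_0^\infty e^{-\xi t}(1+t+t^3)^{-1/2}dt$ is transcendental for all but finitely many algebraic $\xi>0$ (see §5). For the Gompertz function the bounds are explicit.

**Theorem 3.** *Let $S$ be a finite set of positive algebraic numbers whose quotients generate a group of rank $r$. After deleting at most $r+1$ of the numbers $\delta(\xi)$, $\xi\in S$, the rest are algebraically independent over $\mathbb L(\gamma+\log\xi:\xi\in S)$. In particular:*

* *At most two of the numbers $\delta(2^j)$, $j\in\mathbb Z$, are algebraic. Thus one of $\delta(1),\delta(2),\delta(4)$ is transcendental.*
* *For all but at most $\pi(N)+2$ of the fractions $\xi=a/b$ with $1\le a,b\le N$, the numbers $\gamma+\log\xi$ and $\delta(\xi)$ are algebraically independent.*

### Method and credits

By André's theory, a Borel sum is a combination of E-functions whose coefficients involve $\log x$ and constants of unknown nature, such as $\gamma$. These constants block the usual argument at any single point. However, the same constants occur at every point.

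We construct derivations of the field $\mathbb C$ that move the relevant E-values at one point and kill those at the other points. Each unknown constant then costs one linear condition in total, however many points are used.

Our derivations of functions are an algebraic form of Écalle's alien derivations, and §3 is a variant of Ramis's density theorem [MR], [PS]. Fischler and Rivoal [FR3] used Beukers's results to define a Galois action on E-values; we descend derivations in a similar spirit. Delaygue [De] used a separation condition like ours to prove linear independence of E-values.

## 2. Setting and the main inequality

Functions live on the Riemann surface of $\log x$. The E-functions form a $k[x]$-algebra $\mathcal E$ of entire functions, stable under $d/dx$ and under $x\mapsto\eta x$ for $\eta\in k$. Define
$$\mathcal R=\mathbb C[x^{\mathbb Q},\log x],\qquad \mathcal B=\mathcal R[e^{\rho x}:\rho\in k],\qquad \Omega=\operatorname{Frac}\mathcal B,$$
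and let $\mathcal N\supset\mathcal B$ be the ring of $\mathcal R$-linear combinations of E-functions.

We also use the formal ring
$$\widehat{\mathcal N}=\bigoplus_{\rho\in k}e^{\rho x}\,\mathcal P[\log x],\qquad \mathcal P=\bigcup_{q\ge1}\mathbb C((x^{-1/q})),$$
graded by $\rho$. It is a differential domain whose fraction field has constants $\mathbb C$ [PS, §3.2].

We quote the following results.

**(A) André's structure theorem** ([An, §4, especially Theorem 4.3]; see also [FR1]). The minimal operator of a G-function is a G-operator, and it is Fuchsian (Chudnovsky, Katz). An *E-operator* is the image of a G-operator under $t\mapsto-d/dx$, $d/dt\mapsto x$. Every E-function is killed by an E-operator. An E-operator of order $\mu$ has $\mu$ independent solutions in $\mathcal N$, and $\mu$ independent homogeneous solutions in $\widehat{\mathcal N}$.

If $\Psi\in k[t,d/dt]$ is a minimal operator for $g$, integration by parts shows that the E-operator attached to $t^N\Psi$ kills the Borel sum $f$ for large $N$. Hence *every Borel sum lies in $\mathcal N$*.

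**(B) Beukers's division theorem** [Be, Proposition 4.1]. If $F\in\mathcal E$ vanishes at $\xi\in k^\times$, then $F/(x-\xi)\in\mathcal E$.

**(C) Borel summation.** On the ring generated by $\mathbb C[x^{\pm1}]$ and the Borel sums in a fixed direction, asymptotic expansion is an injective homomorphism of differential rings into $\mathbb C((1/x))$. This is the standard consequence of the convolution formula and Watson's lemma.

**(D) Picard–Vessiot theory** [PS, Chapter 1]. Over a differential field $K$ with constants $\mathbb C$, the Picard–Vessiot extension $M$ of an equation is unique up to isomorphism. Its group $G$ is algebraic of dimension $\operatorname{trdeg}_KM$, and the Galois correspondence holds. The group is connected if $K$ is algebraically closed in $M$. Its Lie algebra consists of the $K$-linear derivations of $M$ commuting with $d/dx$. Restriction to a Picard–Vessiot subextension is surjective on groups, and hence on Lie algebras.

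**(E) Algebraic groups over $\mathbb C$** [Bo, §§2.2 and 7]. A group generated by closed connected subgroups is closed, and its Lie algebra is generated by theirs. In a rational representation, a connected group and its Lie algebra have the same stable subspaces.

We also need an elementary fact.

**(F)** A meromorphic function on the surface of $\log x$ that is algebraic over $\mathbb C(x)$ lies in $\mathbb C(x^{\mathbb Q})$. Indeed, it has finitely many branches. It is therefore a single-valued algebraic function of some $x^{1/q}$, and so a rational function of $x^{1/q}$.

### The main inequality

For an operator $\Phi=\sum_{i=0}^dx^i\chi_i(d/dx)\in k[x,d/dx]$ with $\chi_d\ne0$, let $\Lambda(\Phi)$ be the set of roots of the polynomial $\chi_d$.

Any $Y\in\mathcal N^n$ can be written as $Y=PF$, where $P$ is a matrix over $\mathcal R$ and $F=(F_j)$ is a column of E-functions. Choose nonzero operators $\Phi_j\in k[x,d/dx]$ with $\Phi_jF_j=0$, and put
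$$\Lambda=\bigcup_j\Lambda(\Phi_j),\qquad W=(\Lambda-\Lambda)\setminus\{0\}.$$
Call $S\subset k^\times$ *separated* if the finite sets $\xi W$, $\xi\in S$, are pairwise disjoint.

**Theorem 4.** *Suppose that $Y=PF$ satisfies $Y'=AY$ with $A\in M_n(\mathbb C(x))$, and put $m=\operatorname{trdeg}_\Omega\Omega(Y)$. Let $S\subset k^\times$ be a finite separated set containing no pole of $A$. Let $K\subset\mathbb C$ be a field of finite transcendence degree containing the entries of $P(\xi)$ for all $\xi\in S$. Then*
$$\operatorname{trdeg}_{K\mathbb L}K\mathbb L\big(Y(\xi):\xi\in S\big)\ \ge\ m|S|-\operatorname{trdeg}_{\mathbb Q}K.$$

## 3. Derivations of functions

### 3.1. A grading of $\mathcal N$

List the countably many E-operators, together with $(x\frac d{dx})^2$ and the operators $x\frac d{dx}-a$ for $a\in\mathbb Q$. Let $V_\nu\subset\mathcal N$ be the sum of the solution spaces of the first $\nu$ operators. These finite-dimensional spaces generate $\mathcal N$ as a $\mathbb C$-algebra. Fix a direction $\theta$.

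**Lemma 5.** *There is an injective homomorphism of differential $\mathbb C[x^{\mathbb Q}]$-algebras $\iota:\mathcal N\to\widehat{\mathcal N}$ that has graded image and sends every Borel sum in direction $\theta$ to its series.*

*Proof.* Start with the ring generated by $\mathbb C[x^{\mathbb Q}]$ and these Borel sums. Asymptotic expansion embeds it in $\mathcal P$, by (C) and because exponents in different classes modulo $\mathbb Z$ cannot cancel. Extend this embedding to the fraction field.

Now adjoin the solutions of the listed operators, one operator at a time. By (A), each operator has a full set of solutions both in $\operatorname{Frac}\mathcal N$ and in $\operatorname{Frac}\widehat{\mathcal N}$. Both fields have constants $\mathbb C$. By uniqueness of Picard–Vessiot extensions, the embedding extends at each step.

The resulting map sends each solution space onto the corresponding formal solution space, which has a homogeneous basis. So $\iota(\mathcal N)$ is generated by homogeneous elements of $\widehat{\mathcal N}$. ∎

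Pulling back by $\iota$ gives an algebra grading $\mathcal N=\bigoplus_{\rho\in k}\mathcal N_\rho$. The operator $d/dx$ preserves degrees, and each $V_\nu$ is graded. The differential equations of $\log x$ and $e^{\rho x}$ give $\iota(\log x)\in\log x+\mathbb C$ and $\iota(e^{\rho x})\in\mathbb C^\times e^{\rho x}$. Thus $\mathcal R\subset\mathcal N_0$ and $e^{\rho x}\in\mathcal N_\rho$.

**Lemma 6.**

* *(i) If $u\in\mathcal N$ and $\Phi u=0$, then $u\in\bigoplus_{\rho\in\Lambda(\Phi)}\mathcal N_\rho$.*
* *(ii) Borel sums in direction $\theta$ that are algebraically independent over $k(x)$ remain so over $\Omega$.*

*Proof.* (i) The operator $\Phi$ kills each homogeneous component $u_\rho$. If $u_\rho\neq0$, write
$$\iota(u_\rho)=e^{\rho x}\big(x^ap(\log x)+\text{lower powers of }x\big),\qquad p\ne0.$$
The coefficient of $e^{\rho x}x^{a+d}$ in $\Phi\,\iota(u_\rho)$ is $\chi_d(\rho)p(\log x)$. Hence $\chi_d(\rho)=0$.

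(ii) The $k[x^{\pm1}]$-module $\iota(\mathcal B)$ has the basis $c\,x^a(\log x)^je^{\rho x}$, where $c$ runs through a $k$-basis of $\mathbb C$ and $0\le a<1$. This basis remains linearly independent over $k((1/x))$, which contains the series of our Borel sums. A polynomial relation over $\mathcal B$ therefore splits into relations over $k[x^{\pm1}]$. ∎

### 3.2. Alien derivations

Let $\mathfrak g$ be the Lie algebra of $\mathbb C[x^{\mathbb Q}]$-linear derivations of $\mathcal N$ that commute with $d/dx$. It preserves the kernel in $\mathcal N$ of every operator in $\mathbb C[x,d/dx]$. In particular it preserves each $V_\nu$. So every element of $\mathcal N$ lies in a finite-dimensional graded $\mathfrak g$-stable space, namely the span of the products of bounded length of elements of some $V_\nu$.

Let $\mathfrak g_\omega$ consist of those $\partial\in\mathfrak g$ with $\partial\mathcal N_\rho\subset\mathcal N_{\rho+\omega}$ for all $\rho$. Any $\partial\in\mathfrak g$ has homogeneous components $\partial_\omega\in\mathfrak g_\omega$, and $\partial u=\sum_\omega\partial_\omega u$ is a finite sum for each $u$.

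Call a derivation *alien* if it lies in $\mathfrak g_\omega$ for some $\omega\ne0$. Alien derivations are locally nilpotent, since they shift degrees in finite-dimensional graded spaces. They kill $\mathcal B$, since they preserve the spaces $\mathbb Ce^{\rho x}$ and $\mathbb C+\mathbb C\log x$, each of which lies in a single degree.

**Lemma 7.** *An element of $\mathcal N$ killed by all alien derivations lies in $\mathcal B$.*

*Proof.* These elements form a graded subalgebra $\mathcal I$ containing every $e^{\rho x}$. It suffices to show that $\mathcal I_0=\mathcal I\cap\mathcal N_0$ lies in $\mathcal R$. Since $[\mathfrak g_\omega,\mathfrak g_0]\subset\mathfrak g_\omega$, the space $\mathcal I_0$ is stable under $\mathfrak g_0$. It is therefore stable under $\mathfrak g$.

Let $M_\nu$ be the differential field generated by $V_\nu$ over $\mathbb C(x^{\mathbb Q})$. It is a Picard–Vessiot extension, and its group $G_\nu$ is connected by (F). By (D), each element of $\operatorname{Lie}G_\nu$ extends successively to $M_{\nu+1},M_{\nu+2},\dots$. The extension preserves all the solution spaces, so it defines an element of $\mathfrak g$.

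Let $u\in\mathcal I_0$ be nonzero, and choose $\nu$ with $u\in\mathbb C[V_\nu]$. The span $U$ of the orbit $G_\nu u$ is a finite-dimensional rational representation. By (E), it is generated by $u$ under $\operatorname{Lie}G_\nu$. Hence $U\subset\mathcal I_0\subset\mathcal N_0$.

For a basis $u_1,\dots,u_d$ of $U$, consider the Wronskian operator
$$y\longmapsto \operatorname{Wr}(u_1,\dots,u_d,y)/\operatorname{Wr}(u_1,\dots,u_d).$$
Its coefficients are fixed by $G_\nu$, so they lie in some $\mathbb C(x^{1/q})$. After enlarging $q$, it has the full space of formal solutions $\iota(U)\subset\mathbb C((x^{-1/q}))[\log x]$. It is therefore regular singular at infinity in the variable $x^{1/q}$. By Fuchs's theorem [PS, §§3.1, 5.1], $u$ grows at most polynomially as $x\to\infty$ in every sector of bounded opening.

Enlarging $q$ again, write $u=\sum_{j=0}^Jh_j(x^{1/q})(\log x)^j$, where each $h_j$ is holomorphic on $\mathbb C^\times$ with at most a pole at $0$. Evaluate $u$ at the points $xe^{2\pi iql}$ for $0\le l\le J$, and solve for the $h_j$. The Vandermonde determinant is a nonzero constant, so each $h_j$ has polynomial growth. Thus each $h_j$ is a Laurent polynomial, and $u\in\mathcal R$. ∎

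**Lemma 8.** *An element $h\in\operatorname{Frac}\mathcal N$ killed by all alien derivations lies in $\Omega$.*

*Proof.* The nonzero ideal $I=\{v\in\mathcal N:vh\in\mathcal N\}$ is stable under alien derivations. So it contains a nonzero finite-dimensional space $U$ stable under all of them. Let $b\ne0$ be the Wronskian of a basis of $U$. Expanding along the undifferentiated row shows that $b\in I$.

For alien $\partial$ we have $\partial b=\operatorname{tr}(\partial|_U)\,b=0$, because $\partial|_U$ is nilpotent. Lemma 7 now applies to both $b$ and $bh$. Hence $h\in\Omega$. ∎

Let $\mathfrak a\subset\mathfrak g$ be the Lie algebra generated by the alien derivations.

**Proposition 9.** *If $Y\in\mathcal N^n$ satisfies $Y'=AY$ with $A\in M_n(\mathbb C(x))$, then*
$$\dim_{\mathbb C}\{\partial Y:\partial\in\mathfrak a\}=\operatorname{trdeg}_\Omega\Omega(Y).$$

*Proof.* Choose $\nu$ so that the Picard–Vessiot extension $M$ of $\Omega$ generated by $V_\nu$ contains the entries of $Y$. Let $G\subset GL(V_\nu)$ be its group.

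For each alien $\partial$, the automorphisms $\exp(s\partial)$, $s\in\mathbb C$, define a closed connected unipotent subgroup of $G$. Let $H$ be the group generated by all these subgroups. It is closed by (E).

An element of $M$ fixed by $H$ is killed by all alien derivations, so it lies in $\Omega$ by Lemma 8. The Galois correspondence gives $H=G$. By (E), restriction maps $\mathfrak a$ onto $\operatorname{Lie}G$.

The field $\Omega(Y)$ is a differential subfield of $M$. The kernel of $\partial\mapsto\partial Y$ on $\operatorname{Lie}G$ is the Lie algebra of $\operatorname{Gal}(M/\Omega(Y))$. The image therefore has dimension
$$\operatorname{trdeg}_\Omega M-\operatorname{trdeg}_{\Omega(Y)}M=\operatorname{trdeg}_\Omega\Omega(Y).\qquad∎$$

## 4. Derivations of numbers

**Lemma 10.** *For $\partial\in\mathfrak a$ and $\xi\in k^\times$, there is a derivation $D:\mathbb C\to\mathbb C$ that kills $\mathbb L$ and satisfies*
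$$D\big(E(\xi)\big)=(\partial E)(\xi)\qquad\text{for every }E\in\mathcal E.$$

*Proof.* If $E(\xi)=0$, then (B) gives $E=(x-\xi)\widetilde E$ with $\widetilde E\in\mathcal E$. So $\partial E=(x-\xi)\partial\widetilde E$ vanishes at $\xi$.

The formula therefore gives a well-defined map from the ring $\{E(\xi):E\in\mathcal E\}$ to $\mathbb C$. This map is additive and obeys the Leibniz rule. In characteristic zero, it extends to a derivation of $\mathbb C$. It kills $k$, and taking $E=e^{\alpha x/\xi}\in\mathcal B$ shows that it kills each $e^\alpha$ with $\alpha\in k$. ∎

### Proof of Theorem 4

**Step 1: choosing derivations.** Let $N_j$ be the kernel of $\Phi_j$ in $\mathcal N$. It is $\mathfrak g$-stable, and by Lemma 6(i) its degrees lie in $\Lambda$. An alien derivation whose degree is not in $W$ therefore kills every $N_j$. So does any iterated bracket involving such a derivation, and that bracket then kills $Y=PF$.

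By Proposition 9, we can thus choose $\partial_1,\dots,\partial_m$ such that:

* each $\partial_i$ is an iterated bracket, possibly of length one, of alien derivations with degrees in $W$;
* the vectors $\partial_1Y,\dots,\partial_mY$ are linearly independent over $\mathbb C$.

The vectors $\partial_iY$ all solve $Z'=AZ$. By uniqueness of solutions at an ordinary point,
$$(\partial_1Y)(\xi),\dots,(\partial_mY)(\xi)\ \text{ are linearly independent for every }\xi\in S.\tag{2}$$

**Step 2: separating the points.** Let $D_{\xi,i}$ be a derivation attached to $\partial_i$ and $\xi$ by Lemma 10. Take $\xi'\in S$ with $\xi'\ne\xi$, and put $\eta=\xi'/\xi$.

The E-function $F_j(\eta x)$ is killed by the operator $\Phi_j(\eta x,\eta^{-1}d/dx)$. By Lemma 6(i), the kernel of this operator has degrees in $\eta\Lambda$. Since $S$ is separated, $W$ is disjoint from $\eta(\Lambda-\Lambda)$. So every alien derivation with degree in $W$ kills $F_j(\eta x)$, and hence so does each $\partial_i$.

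The value of $F_j(\eta x)$ at $\xi$ is $F_j(\xi')$. Therefore
$$D_{\xi,i}\big(F(\xi')\big)=\begin{cases}(\partial_iF)(\xi),&\xi'=\xi,\\0,&\xi'\in S\setminus\{\xi\}.\end{cases}\tag{3}$$

**Step 3: eliminating the constants.** For $c=(c_{\xi,i})\in\mathbb C^{m|S|}$, put $D_c=\sum c_{\xi,i}D_{\xi,i}$. A derivation kills $K$ as soon as it kills a transcendence basis of $K$. Hence the space $C=\{c:D_c|_K=0\}$ satisfies
$$\dim C\ge m|S|-\operatorname{trdeg}_{\mathbb Q}K.$$
For $c\in C$ and $\xi\in S$, equation (3) and the identity $\partial_iY=P\,\partial_iF$ give
$$D_c\big(Y(\xi)\big)=P(\xi)\,D_c\big(F(\xi)\big)=\sum_{i=1}^mc_{\xi,i}\,(\partial_iY)(\xi).$$

Let $T=K\mathbb L(Y(\xi):\xi\in S)$. By (2), the linear map $c\mapsto D_c|_T$ embeds $C$ in $\operatorname{Der}_{K\mathbb L}(T,\mathbb C)$. That space has dimension $\operatorname{trdeg}_{K\mathbb L}T$ over $\mathbb C$, which proves the theorem. ∎

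## 5. Proofs of the main results

### Proof of Theorem 1

The domain $k[x,Y]$ has dimension $m+1$, and evaluation at $\xi$ has nonzero kernel. Hence
$$\tau(\xi)\le\operatorname{trdeg}_{\mathbb Q}\mathbb Q(Y(\xi))\le m.\tag{4}$$
This proves the last assertion of the theorem.

By (A) we can write $Y=PF$, and Lemma 6(ii) gives $\operatorname{trdeg}_\Omega\Omega(Y)=m$. Let $K_0$ be generated over $k$ by $\pi$ and the finitely many complex coefficients occurring in $P$. Put $c_0=\operatorname{trdeg}_{\mathbb Q}K_0$. Discard the finitely many poles of $A$.

Let $S$ be a finite separated set generating a group of rank $r(S)$. The field $K=K_0(\log\xi:\xi\in S)$ contains the entries of every $P(\xi)$, because $\xi^a\in k$ for $a\in\mathbb Q$. Its transcendence degree is at most $c_0+r(S)$. The left side of the inequality in Theorem 4 is at most $\sum_{\xi\in S}\tau(\xi)$. Therefore
$$\sum_{\xi\in S}\big(m-\tau(\xi)\big)\le c_0+r(S).\tag{5}$$

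Put $w=|W|^2+1$. For a given $\xi$, at most $|W|^2$ points $\xi'$ satisfy $\xi W\cap\xi'W\ne\emptyset$. A greedy choice shows that every finite set $S_0$ has a separated subset of size at least $|S_0|/w$.

**(a)** By (5), a separated set of points with $\tau<m$ in a group of rank $r$ has at most $c_0+r$ elements. So that group contains at most $w(c_0+r)$ such points.

**(b)** If $\tau\le m-2$ on a separated set $S$, then (5) gives $2|S|\le c_0+|S|$. So there are at most $wc_0$ such points in $k^\times$.

**(c)** Write $Y=\sum_jY_j(\log x)^j$, where the entries of each $Y_j$ are $\mathbb C[x^{\mathbb Q}]$-combinations of E-functions. For a suitable $q\ge1$, continuation $q$ times around $0$ fixes $Y$ and every $Y_j$. Thus
$$Y=\sum_jY_j(\log x+2\pi iql)^j\qquad\text{for all }l\in\mathbb Z,$$
which forces $Y=Y_0$. We may therefore choose $P$ without logarithms and take $K=K_0$. Then (5) holds without the term $r(S)$, so at most $wc_0$ points have $\tau<m$. ∎

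### Proof of Corollary 2

The derivative of a Borel sum is a Borel sum, obtained by replacing $g$ with $-tg$. By (A), adjoining finitely many derivatives extends $f$ to a vector $Y$ as in Theorem 1. If $f$ has finitely many branches, so does $Y$. It suffices to prove (i) and (ii) for all but finitely many of the points with $\tau(\xi)=m$.

At such a point, (4) shows that the kernel of evaluation on $k[x,Y]$ is a prime of height one. Different points give different primes. A nonzero element of a Noetherian domain lies in only finitely many primes of height one. So any fixed nonzero $h\in k[x,Y]$ vanishes at only finitely many of these points.

**(i)** Put $m_0=\operatorname{trdeg}_{k(x)}k(x)(f)$. Choose a transcendence basis $z_1,\dots,z_m$ among the entries of $Y$, with $z_1,\dots,z_{m_0}$ among the $f_j$. Each entry of $Y$ satisfies a polynomial equation over $k[x,z_1,\dots,z_m]$. Let $h$ be the product of the leading coefficients of these equations.

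If $h(\xi)\ne0$, the entries of $Y(\xi)$ are algebraic over $k(z_1(\xi),\dots,z_m(\xi))$. Since $\tau(\xi)=m$, the $z_i(\xi)$ are algebraically independent over $\mathbb L$. This gives the lower bound $m_0$. The upper bound follows as in (4).

**(ii)** The field $k(x)$ is algebraically closed in $k(x)(f)$. Indeed, an algebraic element lies in $\mathbb C(x^{\mathbb Q})$ by (F), and its expansion at infinity lies in $k((1/x))$. It therefore belongs to $k(x)$.

Put $B=k[x,f]$. The generic fibre of $\operatorname{Spec}B\to\mathbb A^1$ is thus geometrically integral. By the Bertini–Noether theorem (EGA IV, 9.7.7), $B/(x-\xi)$ is a domain of dimension $m_0$ for all but finitely many $\xi$.

By (i), its quotient $k[f(\xi)]$ has the same dimension, so the quotient map is an isomorphism. Hence $Q(f(\xi))=0$ implies $Q(f)=(x-\xi)Q_1(x,f)$ for some polynomial $Q_1$ over $k$. Take $\widetilde Q=Q-(x-\xi)Q_1$.

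Finally, algebraic Laurent series converge. A Borel sum with divergent series is therefore transcendental over $k(x)$, and (i) gives the last assertion. ∎

### A family with finitely many exceptions

Let $Q\in\mathbb Q[t]$ be positive on $[0,\infty)$. Let $a\in\mathbb Q$ satisfy $\beta:=a\deg Q\notin\mathbb Z$. The algebraic function $Q^a$ is a G-function and is not a polynomial. Put
$$f(x)=\int_0^\infty Q(t)^ae^{-xt}\,dt.$$
For a sufficiently large $R$, expand $Q(t)^a=\sum_{j\ge0}c_jt^{\beta-j}$ on $|t|\ge R$. Integrate this expansion against $e^{-xt}$ from $+\infty$ to $R$, once around $|t|=R$ counterclockwise, and back to $+\infty$.

The result is $(e^{2\pi i\beta}-1)f(x)$ plus an entire function. Applying Hankel's formula term by term gives
$$f(x)=x^{-\beta-1}\sum_{j\ge0}c_j\,\Gamma(\beta+1-j)\,x^j+\text{an entire function},$$
where the power series is entire. So $f$ has finitely many branches. By Corollary 2, $f(\xi)$ is transcendental for all but finitely many $\xi\in k^\times$.

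### Proof of Theorem 3

Let $\operatorname{Ein}(x)=\int_0^x(1-e^{-t})\,dt/t$, which is an E-function. We use the classical identities
$$\delta(x)=e^x\operatorname{Ein}(x)-(\gamma+\log x)e^x,\qquad \delta'=\delta-1/x.$$
Apply Theorem 4 with
$$Y=\begin{pmatrix}1\\\delta\end{pmatrix},\qquad 
P=\begin{pmatrix}1&0&0\\0&-\gamma-\log x&1\end{pmatrix},\qquad 
F=\begin{pmatrix}1\\e^x\\e^x\operatorname{Ein}(x)\end{pmatrix}.$$
Euler's series diverges, so $m=1$ by Lemma 6(ii). The entries of $F$ are killed respectively by
$$\tfrac d{dx},\qquad \tfrac d{dx}-1,\qquad \tfrac d{dx}\big(\tfrac d{dx}-1\big)\,x\,\big(\tfrac d{dx}-1\big).$$
Hence $\Lambda=\{0,1\}$ and $W=\{\pm1\}$. Every set of positive algebraic numbers is therefore separated.

The field $K=\mathbb Q(\gamma+\log\xi:\xi\in S)$ has transcendence degree at most $r+1$. By Theorem 4, at least $|S|-r-1$ of the numbers $\delta(\xi)$ are algebraically independent over $K\mathbb L$.

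For powers of $2$ we have $r\le1$. For the fractions $a/b$ with $1\le a,b\le N$ we have $r=\pi(N)$, and we delete at most one further point at which $\gamma+\log\xi$ is algebraic. ∎

## 6. What remains open

The proof bounds the number of exceptional points but does not locate them. It therefore does not show that $\gamma$, $\delta(1)$, or any other prescribed value $\delta(\xi)$ is irrational.

The loss in Theorem 4 cannot be removed in that generality. The function $\delta(x)-\delta(1)e^{x-1}$ lies in $\mathcal N$, satisfies the same differential equation as $\delta$, and vanishes at $1$. Reaching a prescribed point requires arithmetic information about the constants in $P$, which our argument never uses.
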